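\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,times}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}
\makeatletter\let\c@equation\c@thm\makeatother

\def\cX{{\mathscr X}}\def\cV{{\mathscr V}}\def\cC{{\mathscr C}}
\def\cO{{\mathscr O}}\def\cF{{\mathscr F}}\def\cG{{\mathscr G}}
\def\cH{{\mathscr H}}\def\cK{{\mathscr K}}\def\cB{{\mathscr B}}
\def\cE{{\mathscr E}}\def\fo{{\mathfrak o}}\def\fm{{\mathfrak m}}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\bF{{\mathbb F}}
\def\bP{{\mathbb P}}\def\bA{{\mathbb A}}\def\Gm{{\mathbb G}_{\rm m}}
\def\CH{{\rm CH}}\def\Br{{\rm Br}}\def\Pic{{\rm Pic}}\def\Hom{{\rm Hom}}
\def\Spec{{\rm Spec}}\def\cl{{\rm cl}}\def\an{{\rm an}}
\def\et{\text{\rm \'et}}\def\div{{\rm div}}\def\dlog{d{\rm log}}
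\def\Lam{\varLambda}\def\lam{\lambda}\def\ep{\varepsilon}
\def\lra{\longrightarrow}\def\qz{\Q/\Z}

\begin{document}
\title[One-cycles and syntomic cohomology]{One-cycles on regular schemes over $p$-adic integer rings and syntomic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cX$ be a regular projective flat scheme of relative dimension $d$ over the integer ring of a $p$-adic field. We prove that the cycle class map from $\CH_1(\cX)/p^r$ to the syntomic cohomology $H^{2d}(\cX,\Z/p^r(d))$ is bijective, with no condition on $p$, $d$ or the closed fiber. The semistable case answers a question left open by Saito and Sato. In that case we deduce an existence theorem for characters of zero-cycles, and a formula for the left kernel of the Brauer-Manin pairing on the completed Chow group.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a finite extension of $\Q_p$, and let $X$ be a smooth projective variety over $k$ of dimension $d\ge1$. Evaluation of Brauer classes at closed points defines the Brauer-Manin pairing
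\begin{equation}\tag{M}\label{M}
\CH_0(X)\times\Br(X)\lra\qz .
\end{equation}
For a curve both kernels are zero, by Lichtenbaum \cite{Li}. If $X$ has a regular proper model $\cX$, the right kernel is $\Br(\cX)$ in every dimension. This is due to Colliot-Th\'el\`ene and Saito \cite{CTS} away from $p$ and to Saito and Sato \cite{SS2} at $p$; the purity assumed in \cite{SS2} has since been proved in \cite{Ce}. The left kernel contains all divisible elements, and it can be larger \cite{PS}. So $\CH_0(X)$ may have characters of finite order which are not Brauer classes. The aim of this paper is to describe all such characters.

\subsection{}
Let $\fo$ be the integer ring of $k$. Let $\cX$ be a regular integral scheme, projective and flat over $\fo$, with generic fiber $X$ and reduced closed fiber $Y$. The group $\CH_0(X)$ is the quotient of $\CH_1(\cX)$ by the classes of curves in $Y$. When $Y$ has simple normal crossings and $m$ is prime to $p$, the main theorem of \cite{SS1} gives an isomorphism
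\[ \CH_1(\cX)/m\simeq H^{2d}_\et(\cX,\mu_m^{\otimes d}). \]
At $p$, the role of $\mu_m^{\otimes d}$ is played by the syntomic complex $\Z/p^r(d)$ of \cite{BL}. The following is our main theorem.

\begin{thm}\label{main}
For every $r\ge1$, the cycle class map
\[ \cl:\CH_1(\cX)/p^r\lra H^{2d}_\et(\cX,\Z/p^r(d)) \]
is an isomorphism of finite groups.
\end{thm}

The closed fiber may be non-reduced and arbitrarily singular, and $k$ may be arbitrarily ramified. When $\cX$ is semistable, $\Z/p^r(d)$ is the $p$-adic \'etale Tate twist ${\mathfrak T}_r(d)$ of Sato \cite{Sa}, by \cite{BM}. Saito and Sato proved that the cycle class map is then surjective, and left its injectivity open (\cite{SS2} \S1.3).

\begin{thm}\label{sst}
If $\cX$ has good or semistable reduction, then the map
$\varrho:\CH_1(\cX)/p^r\to H^{2d}_\et(\cX,{\mathfrak T}_r(d))$ of Saito and Sato is bijective.
\end{thm}

For general $\cX$ we define $\cl$ by means of the Gysin maps constructed in \cite{Ta} and \cite{AS}. They serve no other purpose. Theorem \ref{sst}, the results of \S\ref{intro2} and the finiteness of $\CH_1(\cX)/p^r$ do not depend on them. We prove nothing for varieties which are not known to have a regular model.

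\subsection{}\label{intro2}
An element of $H^3_{Y,\et}(\cX,\Gm)$ has an invariant in $\qz$ on the normalization of each curve in $\cX$. On the curves through a closed point $y$ which are not contained in $Y$, this invariant is the evaluation of a class in $\Br(\cO^h_{\cX,y}[p^{-1}])$. Let
\[ N(\cX)\subset H^3_\et(\cX,\Gm) \]
be the subgroup of classes which vanish on $X$ and on the normalization of every curve in $Y$.

\begin{thm}\label{dual}
Assume that $\cX$ has good or strictly semistable reduction. Then{\rm:}
\begin{enumerate}
\item[(1)] $H^3_{Y,\et}(\cX,\Gm)$ is the group of all characters of finite order of $\CH_1(\cX)$. In particular, every character of finite order of $\CH_0(X)$ is given by a Brauer class on the generic fiber of each $\Spec(\cO^h_{\cX,y})$.
\item[(2)] There is an exact sequence
\[ 0\lra\Br(X)/\Br(\cX)\lra\Hom(\CH_0(X),\qz)_{\rm tors}\lra N(\cX)\lra0 . \]
Hence the left kernel of \eqref{M} on $\varprojlim_m\CH_0(X)/m$ is the Pontryagin dual of $N(\cX)$.
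\end{enumerate}
\end{thm}

\begin{cor}\label{ci}
Assume that $\cX$ is smooth over $\fo$ and that $H^0(Y,\Omega^1_Y)=H^0(Y,\Omega^2_Y)=0$. Then the specialization map $\CH_0(X)/m\to\CH_0(Y)/m$ is bijective for every $m\ge1$. In particular, if $\cX$ is a smooth complete intersection in a projective space over $\fo$ and $d\ge3$, then the degree zero part of $\CH_0(X)$ is divisible.
\end{cor}

\subsection{}
Earlier results on the $p$-part concern special varieties, notably products of curves with conditions on their reduction (see \cite{RS}, \cite{GL}). They were motivated by the finiteness conjectures of Colliot-Th\'el\`ene \cite{CT}. Away from $p$, Bloch (appendix to \cite{EW}) and Kerz, Esnault and Wittenberg \cite{KEW} approached the theorem of \cite{SS1} by restricting one-cycles to the closed fiber. The latter authors also proposed a $p$-adic version using Milnor $K$-sheaves of thickenings of $Y$. For smooth $\cX$, L\"uders \cite{Lu} proved that this restriction map is surjective and related it to $\varrho$. We too pass through the Nisnevich cohomology of Milnor $K$-sheaves along $Y$.

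The proof has two main steps. The first shows that a one-cycle which dies in that cohomology is divisible by $p^r$. This is reduced to a statement on the Berkovich tube of one closed point. We cut the tube by walls $|h|=\rho$. At a point where $d$ walls meet, we attach to a symbol $\{u_1,\dots,u_d\}$ the zero-cycle
\[ \div\bigg(\frac{u_1-e_1}{1-e_1}\bigg)\cdots\div\bigg(\frac{u_d-e_d}{1-e_d}\bigg), \]
where $e_1,\dots,e_d$ are rescaled high powers of the functions defining the walls. The formula is modelled on Voevodsky's proof of the cancellation theorem \cite{V1}. It turns every relation between symbols into the divisor of a function on a curve which is close to $1$ on the boundary of a compact set. Such a divisor is divisible by $p^r$.

The second step compares Nisnevich and \'etale cohomology. If the components of $Y$ are smooth, the difference is their Kato homology in degrees $1$ and $2$, which is known to vanish (cf.\ \cite{Su}). We prove the vanishing needed for arbitrary $Y$ from the class field theory of Kato and Saito \cite{KS}, without resolution of singularities.

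\subsection{}
In \S\ref{prelim} we collect known facts and define the cycle class map. The first step occupies \S\ref{restr} and \S\ref{tube}, and the second is \S\ref{van}. Theorems \ref{main} and \ref{sst} are proved in \S\ref{pfmain}. Theorem \ref{dual} and its corollary are proved in \S\ref{pfdual}.

\section*{Notation}
\subsection{}
We keep $k,\fo,\cX,X,Y$ and $d$ as above. We fix a prime element $\pi\in\fo$, and put $n:=p^r$ and $\Lam:=\Z/n$. The inclusion $Y\to\cX$ is denoted by $i$. A point or an integral subscheme of $\cX$ is {\it vertical} if it lies in $Y$, and {\it horizontal} otherwise.

\subsection{}
Sheaves on schemes and their cohomology are taken in the Nisnevich topology, unless the subscript $\et$ appears. Stalks are taken at all points of all \'etale schemes over the given scheme. The dimension of a point $x$ is that of its closure, and $\kappa(x)$ is its residue field. A sign $\pm$ in a formula for cycle classes depends only on $d$.

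\section{Preliminaries}\label{prelim}

\subsection{Syntomic complexes}
We use the following properties of the \'etale complexes $\Lam(m)$.
\begin{enumerate}
\item[(S1)] (\cite{BL} \S\S8--9.) They are multiplicative and satisfy the projective bundle formula. One has $\Lam(0)=\Lam$ and $\Lam(1)=\Gm\otimes^{\mathbb L}\Lam[-1]$. The complex $\Lam(m)$ is $\mu_n^{\otimes m}$ where $p$ is invertible. On regular $\bF_p$-schemes it is $W_r\Omega^m_{\log}[-m]$, and is zero for $m<0$.
\item[(S2)] (\cite{BM} Theorem 1.8.) Let $j:X\to\cX$ be the inclusion. The map $\Lam(d)\to Rj_*\mu_n^{\otimes d}$ is bijective on \'etale cohomology sheaves of degree $<d$. In degree $d$ it is injective, and its image is generated by symbols of units of $\cX$.
\item[(S3)] (\cite{AMMN} \S5, \cite{BEM} Proposition 6.16.) If $A$ is a henselian local ring with residue field $F$ of characteristic $p$, then $H^q_\et(A,\Lam(m))\simeq H^q_\et(F,\Lam(m))$ for $q>m$.
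\item[(S4)] (\cite{Ta}, \cite{AS} \S\S2.2--2.3.) A projective morphism $g:V\to V'$ of regular integral schemes of finite type over $\fo$, of codimension $c$, induces maps $g_!:H^q_\et(V,\Lam(m))\to H^{q+2c}_\et(V',\Lam(m+c))$. They are functorial, commute with restriction to open subsets of $V'$, and satisfy the projection formula. For a divisor, $g_!(1)=c_1(\cO(V))$. For $V=\bP^s_{V'}$, one has $g_!(c_1(\cO(1))^s)=1$.
\end{enumerate}
The maps in (S4) exist for any oriented theory with Nisnevich descent and excision for derived blow-ups. For these properties of syntomic cohomology see \cite{BL} \S9 and \cite{AHI}.

Let $\epsilon:\cX_\et\to\cX_{\rm Nis}$ be the change of sites, and put $\cH^q:=R^q\epsilon_*\Lam(d)$. Let $\cG$ be the Gersten complex of sheaves on $\cX$ with terms
\[ \cG^c:=\bigoplus_{{\rm codim}(x)=c}x_*(K^M_{d-c}/n)\qquad(0\le c\le d). \]
Its complex of global sections has $\CH_1(\cX)/n$ as its cohomology in degree $d$.

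The norm residue theorem \cite{V2} for function fields gives a map $\cH^d\to\cG^0$. Its image has no residue along horizontal divisors. By (S2), it has no residue along vertical divisors either, because $K^M_{d-1}/n$ of a field of characteristic $p$ injects into that of a separable extension (\cite{BK} \S2). So we have a map of complexes
\begin{equation}\label{HG} \cH^d\lra\cG . \end{equation}
Let $\eta$ be a generic point of $Y$, and let $K_\eta$ be the fraction field of $\cO^h_{\cX,\eta}$. By (S2), the stalk $\cH^d_\eta$ injects into $K^M_d(K_\eta)/n$. It is therefore the kernel of the residue map, that is, the subgroup generated by symbols of units.

\subsection{Nisnevich cohomology and class field theory}
Let $W$ be a scheme of finite type over a field, and let $\cF$ be a sheaf on $W$. We write $\dim\cF\le s$ if the stalks of $\cF$ vanish at all points of dimension $>s$. Put
\[ H^q(W^\circ,\cF):=\varinjlim_S H^q(W-S,\cF), \]
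where $S$ runs over the finite sets of closed points. If $\dim\cF\le s$, then $H^q_x(W,\cF)=0$ for $q>s-\dim(x)$ (cf.\ \cite{KS} \S1.2). The coniveau spectral sequence then gives
\begin{equation}\label{cd}
H^q(W,\cF)=0\ \ \text{for } q>s,\qquad H^q(W^\circ,\cF)=0\ \ \text{for } q\ge s .
\end{equation}
In particular, if $\dim W=d$, a map of sheaves which is surjective at the generic points is surjective on $H^d$. A direct image from a point has no higher cohomology.

Let $t=(t_1,\dots,t_d)$ be a system of parameters at a closed point $y\in W$. Let $s$ be a section of $\cF$ over $\{t_1\cdots t_d\ne0\}$, near $y$. It is a \v Cech cocycle for the covering of the punctured neighborhood by the sets $\{t_b\ne0\}$. We write $[s]_t$ for its class in $H^d_y(W,\cF)$ and in $H^d(W,\cF)$.

\begin{thm}[{\bf Kato-Saito}, \cite{KS} Theorems 2.5 and 9.1; cf.\ \cite{K2} \S9]\label{KS}
Let $W$ be an integral projective variety of dimension $d$ over a finite field, and let $I\ne0$ be a coherent ideal. Let $\cK^M_d(I)\subset\cK^M_d(\cO_W)$ be the subsheaf generated by the symbols with an entry in $1+I$, and put $C_I:=H^d(W,\cK^M_d(I))$.
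\begin{enumerate}
\item[(1)] Let $U$ be a smooth dense open subset on which $I$ is trivial. Then $C_I$ is generated by the classes $[x]:=[\{t_1,\dots,t_d\}]_t$, where $x$ is a closed point of $U$ and $t$ is a regular system of parameters at $x$.
\item[(2)] $C_I/n$ is finite. For each character $\psi$ of $C_I/n$, there are a dense open subset $U$ and a character of $\pi_1(U)$ whose value at the Frobenius element of every closed point $x\in U$ is $\psi([x])$.
\end{enumerate}
\end{thm}

\subsection{The cycle class map}\label{cyc}
By a {\it regular curve} we mean a regular horizontal integral closed subscheme $Z\subset\cX$ of dimension one. Such a $Z$ is local; let $y$ be its closed point. We choose generators $f_1,\dots,f_d$ of its ideal at $y$, and regard them as part of the data. Near $y$, the divisor of $f_b$ has a class with supports, with coefficients in $\tau_{\le1}R\epsilon_*\Lam(1)$. The product of these classes is an element
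\[ \langle Z\rangle\in H^{2d}_Z(\cX,\tau_{\le d}R\epsilon_*\Lam(d)). \]
We use the same symbol for its image in $H^{2d}_\et(\cX,\Lam(d))$. Its image in $H^d_Z(\cX,\cH^d)$ is, up to sign, the \v Cech class of $\{f_1,\dots,f_d\}$. Taking successive residues, we see that \eqref{HG} sends it to $\pm[Z]$.

For any integral curve $Z\subset\cX$ with normalization $g:\tilde Z\to\cX$, put $\cl(Z):=g_!(1)$.

\begin{lem}\label{cl}
The map $\cl$ factors through $\CH_1(\cX)/n$, and $\cl(Z)=\langle Z\rangle$ for every regular curve $Z$.
\end{lem}
\begin{proof}
Let $f$ be a non-zero rational function on a two-dimensional integral closed subscheme of $\cX$. Choose a projective resolution $S$ of this surface on which $\div(f)=\sum m_aD_a$ has regular components. Pushing forward $\sum m_ac_1(\cO(D_a))=0$, we get $\sum m_a(D_a\to\cX)_!(1)=0$. If $D_a$ is contracted to a point $y$, its term is zero, since $H^{-2}_\et(y,\Lam(-1))=0$. Otherwise $D_a$ is finite of some degree $\delta$ over the normalization $\tilde Z$ of its image. The extension of function fields is simple. So over a dense open subset of $\tilde Z$, the curve $D_a$ is a divisor of degree $\delta$ in $\bP^1$. Hence $(D_a\to\tilde Z)_!(1)=\delta$, and the first assertion follows.

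Let $Z$ be a regular curve. Let $g:\cX'\to\cX$ be the blow-up along $Z$, and let $e$ be the class, with supports, of the exceptional divisor $E\simeq\bP^{d-1}_Z$. Near $E$, write $\div(f_b)=E+H_b$, and let $a_b$ be the class of this divisor, supported on $E\cup H_b$. The $H_b$ have empty intersection, so $\prod_b(a_b-e)=0$ in the cohomology with supports in $E$. The mixed terms of this product vanish, because $a_b$ becomes zero when its support is forgotten. Thus $g^*\langle Z\rangle=\prod_ba_b=e\cdot(-e)^{d-1}$. Now apply $g_!$. Since $g_!(1)=1$ and $-e|_E=c_1(\cO(1))$, we obtain $\langle Z\rangle=\cl(Z)$.
\end{proof}

\section{Restriction of one-cycles to the closed fiber}\label{restr}

\subsection{Setting and results}
A horizontal one-cycle is a section of $i^*\cG^d$ supported at finitely many closed points of $Y$. So it has a class in $\bigoplus_yH^d_y(Y,i^*\cG)$ and a class in $H^d(Y,i^*\cG)$.

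\begin{thm}\label{res}
A horizontal one-cycle whose class in $H^d(Y,i^*\cG)$ is zero belongs to $n\CH_1(\cX)$.
\end{thm}

We deduce this from a local statement, which will be proved in \S\ref{tube}.

\begin{prop}\label{loc}
Let $y$ be a closed point of $Y$, and let $z$ be a horizontal one-cycle all of whose components pass through $y$. If the class of $z$ in $H^d_y(Y,i^*\cG)$ is zero, then $z\in n\CH_1(\cX)$.
\end{prop}

\subsection{Proof of Theorem \ref{res}}
We will use weak approximation in the following form. Let $L$ be a field of characteristic zero, and let $L_1,\dots,L_s$ be its henselizations at distinct discrete valuations. The $n$-th powers are open in $L_a^\times$. Therefore
\begin{equation}\label{wa}
K^M_q(L)\lra\textstyle\prod_aK^M_q(L_a)/n\quad\text{is surjective for } q\ge1 .
\end{equation}

\begin{lem}\label{circ}
Every element of $H^{d-1}(Y^\circ,i^*\cG)$ is represented by a global section $f\in\Gamma(\cX,\cG^{d-1})$ whose boundary $\partial f$ is horizontal.
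\end{lem}
\begin{proof}
Use the spectral sequence $E_1^{c,m}=H^m(Y^\circ,i^*\cG^c)$. We claim that $E_1^{c,m}=0$ if $c+m=d-1$ and $m\ge1$. Vertical points contribute nothing. Let $x$ be a horizontal point of codimension $c$. Put $q:=d-c=m+1$ and $\cF:=i^*x_*(K^M_q/n)$. This sheaf is supported on $\overline{\{x\}}\cap Y$, which has pure dimension $q$. Consider the map
\[ \cF\lra\cF':=\textstyle\bigoplus_\zeta\zeta_*\zeta^*\cF, \]
where $\zeta$ runs over the generic points of the support. It is bijective at points of dimension $q$. At a point of dimension $q-1$ it is a product of maps of the form \eqref{wa}, so it is surjective. Thus its kernel has dimension $\le q-1$ and its cokernel has dimension $\le q-2$. Since $H^{q-1}(Y^\circ,\cF')=0$, we get $H^{q-1}(Y^\circ,\cF)=0$ from \eqref{cd}. This proves the claim.

So every class is represented by a cocycle in $H^0(Y^\circ,i^*\cG^{d-1})$. The summand of this group at a vertical point $x$ is $\kappa(x)^\times/n$. At a horizontal point $x$ it is the target of \eqref{wa} with $L=\kappa(x)$ and $q=1$. Hence the cocycle lifts to a global section $f$. The cocycle condition says that $\partial f$ has no vertical component.
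\end{proof}

Now let $z$ be as in Theorem \ref{res}, and consider the exact sequence
\[ H^{d-1}(Y^\circ,i^*\cG)\lra\textstyle\bigoplus_yH^d_y(Y,i^*\cG)\lra H^d(Y,i^*\cG). \]
By Lemma \ref{circ} there is an $f$ such that $z-\partial f$ is horizontal and has class zero in each $H^d_y(Y,i^*\cG)$. Proposition \ref{loc} applies to its part through each $y$. This proves Theorem \ref{res}, granted the proposition.

\section{Zero-cycles in a tube}\label{tube}

In this section we prove Proposition \ref{loc}. Let $X^\an$ be the Berkovich space of $X$. Let $T\subset X^\an$ be the tube of $y$, that is, the open set of points with center $y$. Fix a homomorphism $\chi:\CH_1(\cX)\to\Lam$. We evaluate $\chi$ on zero-cycles of $X$ by taking closures, and on zero-cycles of a variety over $X$ by pushing them forward first. It is enough to show that $\chi(z)=0$ for every such $\chi$.

\subsection{Passage to the tube}\label{pass}
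For an \'etale morphism $V\to X$, let $V^\sharp\subset V^\an$ be the set of points which have the same completed residue field as their image. It is open, and $V^\sharp\to X^\an$ is a local homeomorphism (\cite{Be} Theorem 3.4.1). The functor $V\mapsto V^\sharp$ preserves fiber products and takes Nisnevich coverings to coverings. So it defines an exact pull-back functor $\cF\mapsto\cF^\an$ from sheaves on $X$ to sheaves on the topological space $X^\an$. The stalk of $\cF^\an$ at $v$ is $\varinjlim\cF(V)$, the limit being over the pairs $(V,v')$ with $v'\in V^\sharp$ above $v$.

On the smooth variety $X$, the complex $\cG|_X$ is a resolution of a sheaf $\cK$, which is locally generated by symbols of units (\cite{Ro} \S6, \cite{K1}). We write $\cG^\an$ for $(\cG|_X)^\an$. It is a resolution of $\cK^\an$. A closed point $x$ of $X$ lying in $T$ is a section of $\cG^{d,\an}$ with compact support, so it has a class
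\[ [x]\in H^d_c(T,\cG^\an)=H^d_c(T,\cK^\an). \]

\begin{lem}\label{comp}
There is a homomorphism $H^d_y(Y,i^*\cG)\to H^d_c(T,\cK^\an)$ which sends the class of the closure of $x$ to $[x]$, for every closed point $x\in T$.
\end{lem}
\begin{proof}
Let $\cV\to\cX$ be separated, \'etale and of finite type, with generic fiber $V$. Let $\cV^c\subset V^\an$ be the compact set of points which have a center on $\cV$. Put
\[ \cE(\cV):=R\Gamma(\cV^c,(\cG|_V)^\an), \]
computed with Godement resolutions. This is a presheaf of complexes, and it receives a map from $\cG$. For a closed subset $Z\subset\cV$, the fiber of $\cE(\cV)\to\cE(\cV-Z)$ is the cohomology with compact supports of the tube of $Z\times_\cX Y$. An \'etale morphism which is an isomorphism over $Z$ induces an isomorphism of formal completions, hence of these tubes and of the sheaves on them. So $\cE$ satisfies Nisnevich excision, and therefore Nisnevich descent. It vanishes on schemes over $X$. It follows that the map from $\cG$ to the sheafification of $\cE$ factors through $i_*i^*\cG$ in the derived category. Take cohomology with supports in $y$.
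\end{proof}

It remains to construct a homomorphism
\begin{equation}\label{goal}
c:H^d_c(T,\cK^\an)\lra\Lam\quad\text{with}\quad c([x])=\pm\chi(x)
\end{equation}
for the finitely many points $x$ which occur in $z$.

\subsection{A lemma on curves}
Put $\varpi:=p^{r+2}$. The element $1+\varpi s$ has an $n$-th root in the ring $\Z_p\langle s\rangle$ of restricted power series.

\begin{lem}\label{curve}
Let $C$ be a smooth connected curve over $k$ with a morphism to $X$. Let $\Theta\subset C^\an$ be a compact subset which maps into $T$. Let $\phi\in k(C)^\times$ satisfy $|\phi-1|\le|\varpi|$ on the topological boundary of $\Theta$. Then $\chi$ vanishes on the part of $\div(\phi)$ which lies in $\Theta$.
\end{lem}
\begin{proof}
We may assume that $C$ is projective and $\phi$ is not constant. Write $\phi=1+\varpi/\psi$. Let $\cC$ be the normalization of $\bP^1_\fo$ in $k(C)$ with respect to $\psi$. The set $\{|\psi|<1\}$ is the union of the tubes of the finitely many closed points of $\cC$ at which $\psi$ vanishes. These tubes contain all zeros and poles of $\phi$. They are connected, because $\cC$ is normal (\cite{dJ} Lemma 7.3.5), and they do not meet the boundary of $\Theta$. So each of them is contained in $\Theta$ or disjoint from it. Let $S$ be the set of those points whose tube is contained in $\Theta$.

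Let $D$ be the Cartier divisor on $\cC$ which is defined by $\phi=(\psi+\varpi)/\psi$ near $S$ and by $1$ near the other closed points. It is the closure of the part of $\div(\phi)$ in $\Theta$. On the formal completion of $\cC$ along the closed fiber, $\cO(D)$ is glued from two trivial bundles by the function $1+\varpi/\psi$, over an open set on which $\psi$ is a unit. This function has an $n$-th root. By Grothendieck's existence theorem, $\cO(D)\in n\Pic(\cC)$.

Pull $D$ back to the closure of the graph of $C\to X$ in $\cC\times_\fo\cX$, and push the resulting cycle forward to $\cX$. We get an element of $n\CH_1(\cX)$. A vertical component of the pull-back lies over $S$. It is the center of a point of $\Theta$, so it is contracted to $y$. Hence the push-forward is the closure of the zero-cycle in the statement.
\end{proof}

\subsection{A resolution by walls}\label{walls}
Choose an affine open subset $U=\Spec(R)$ of $X$ with $T\subset U^\an$. Choose a sequence of pairs $(h_a,\rho_a)_{a\ge1}$, with $h_a\in R$ and $\rho_a>0$, such that:
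\begin{enumerate}
\item[(i)] the numbers $|\pi|,\rho_1,\rho_2,\dots$ are multiplicatively independent;
\item[(ii)] for each polynomial $h$ in a fixed finite set of generators of $R$, with coefficients in a fixed countable dense subfield of $k$, the numbers $\rho_a$ with $h_a=h$ are dense in ${\mathbb R}_{>0}$.
\end{enumerate}
Finitely many pairs may be prescribed, subject to (i); we do so in \S\ref{point}. Put
\[ \lam_a:=\log(|h_a|/\rho_a),\qquad \Sigma_I:=\{v\in U^\an\mid\lam_a(v)=0\ \text{ for } a\in I\}. \]
By (i) and Abhyankar's inequality, $\Sigma_I$ is empty if $\#I>d$. If $\#I=d$, it is finite: its points are extensions to $k(X)$ of a monomial valuation of the field $k(h_a\mid a\in I)$.

A {\it cell of level $m$} is a subset of $U^\an$ given by a choice of one of the conditions $\lam_a\le0$, $\lam_a=0$, $\lam_a\ge0$ for each $a\le m$. Its {\it codimension} is the number of equalities chosen. The union of the cells of level $m$ which contain a point $v$ is a closed neighborhood of $v$. By (ii), these neighborhoods are compact for large $m$, and they decrease to $\{v\}$. Hence:
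\begin{enumerate}
\item[(iii)] given a compact set and open sets covering it, every cell of large level which meets the compact set is compact and lies in one of the open sets.
\end{enumerate}

For each $a$, the complex $\Z_{\{\lam_a\le0\}}\oplus\Z_{\{\lam_a\ge0\}}\to\Z_{\{\lam_a=0\}}$, $(s,s')\mapsto s-s'$, is a resolution of $\Z$ with free stalks. Tensor a sheaf $\cF$ on $T$ with these complexes for $a\le m$, and pass to the direct limit over $m$. We get a resolution $\cF\to C^\bullet(\cF)$ with
\[ C^q(\cF)=\varinjlim_m\ \bigoplus_\sigma\cF_\sigma . \]
Here $\sigma$ runs over the cells of level $m$ and codimension $q$, and $\cF_\sigma$ is the direct image of $\cF|_{\sigma\cap T}$. The sheaf $C^q(\cF)$ is a direct sum indexed by the set $I$ of equalities. On each summand, the cells of a given level define orthogonal idempotents with sum $1$, each supported on its cell. By (iii), these partitions of unity show that $C^q(\cF)$ is c-soft. Since $C^q(\cF)=0$ for $q>d$, we have
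\[ H^d_c(T,\cK^\an)={\rm Coker}\big(\Gamma_c(T,C^{d-1}(\cK^\an))\to\Gamma_c(T,C^d(\cK^\an))\big). \]

We make this explicit. For $\#I=d$ and $v\in\Sigma_I\cap T$, let $L_v$ be the henselization of $k(X)$ at $v$. As $v$ lies on no other wall,
\[ \Gamma_c(T,C^d(\cK^\an))=\bigoplus_{\#I=d}\ \bigoplus_{v\in\Sigma_I\cap T}K^M_d(L_v)/n . \]
We write $\alpha_{I,v}$ for an element of a summand. Here $I$ is ordered, and a permutation of $I$ acts by its sign. By (iii), $\Gamma_c(T,C^{d-1}(\cK^\an))$ is generated by symbols $\{u_1,\dots,u_d\}$ on compact cells
\begin{equation}\label{cell}
\sigma=\{\lam_a=0\ \ (a\in I),\quad\ep_a\lam_a\le0\ \ (a\in J)\},\qquad\#I=d-1,\quad\ep_a=\pm1,
\end{equation}
of the following kind. The $u_b$ are units on an affine \'etale $U$-scheme $V$, and an open neighborhood of $\sigma$ in $T$ is identified with an open subset of $V^\sharp$. Up to sign, the coboundary of such a generator is
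\begin{equation}\label{cobd}
\sum_{a\in J}\ \sum_{v\in\sigma\cap\Sigma_{(I,a)}}\ep_a\,\{u_1,\dots,u_d\}_{(I,a),v}\,.
\end{equation}

\subsection{From symbols to zero-cycles}\label{cut}
For an integer $N\ge1$ put $e_a:=h_a^N/\pi^{\beta_a}$, where $\beta_a\in\Z$ is chosen so that $|\pi|<\rho_a^N/|\pi|^{\beta_a}\le1$. We omit $N$ from the notation. We have
\begin{equation}\label{est} \log|e_a|=N\lam_a+O(1). \end{equation}
A unit $u$ and its inverse are bounded on a compact set. So on the part of a fixed compact set where $e_a=u$, the function $\lam_a$ tends to zero uniformly as $N\to\infty$.

Fix $I=(a_1,\dots,a_d)$ and $v\in\Sigma_I\cap T$. Let $P$ be a closed point of the torus $\Gm^d$ over $L_v$. It spreads out to a finite morphism $V'\to V$ of integral affine varieties and units $u_1,\dots,u_d$ on $V'$, for some pair $(V,v')$ as in \S\ref{pass}. Let $B\subset V^\sharp$ be a compact neighborhood of $v'$ which embeds in $T$ and meets $\Sigma_I$ only in $v$. Let $B'$ be its inverse image in $V'^{\,\an}$. Consider the closed subscheme
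\[ E:=\{e_{a_1}=u_1,\ \dots,\ e_{a_d}=u_d\}\subset V'. \]
For large $N$, it does not meet the boundary of $B'$. Then $E^\an\cap B'$ is compact and open in $E^\an$. As $E$ is affine, this set consists of finitely many isolated points of $E$. Let $z_N(P)$ be their sum, taken with the intersection multiplicities of the $d$ principal divisors. These points accumulate only above $v'$, so different choices give the same cycle on $X$ for large $N$.

Fix a non-principal ultrafilter on the positive integers. Since $\Lam$ is finite, we can put
\[ \chi_{I,v}(P):=\lim_N\chi(z_N(P))\in\Lam, \]
the limit being along the ultrafilter. We extend $\chi_{I,v}$ linearly to zero-cycles on $\Gm^d$.

Below we intersect principal divisors in various orders. We use the products of \cite{Fu} Chapter 2, which take values in the Chow group of the set-theoretic intersection. They do not depend on the order, and their coefficients at isolated points are well-defined integers.

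\begin{lem}\label{htpy}
Let $W\subset\bA^1\times\Gm^d$ be an integral curve over $L_v$ which is finite and surjective over $\bA^1$. Let $W_0$ and $W_1$ be its fibers over $0$ and $1$. Then $\chi_{I,v}(W_0)=\chi_{I,v}(W_1)$.
\end{lem}
\begin{proof}
Spread $W$ out to a variety $W'$ finite over $V\times\bA^1$, with units $u_1,\dots,u_d$. Let $s$ be the coordinate of $\bA^1$. With $B$ as above, let $B'\subset W'^{\,\an}$ be the compact set of points over $B$ with $|s|\le|\varpi|^{-1}$. Represent the product of the $d$ divisors $\{e_{a_b}=u_b\}$ on $W'$ by a one-cycle supported on their intersection. Let $C$ be the normalization of a component of this cycle, and let $\Theta\subset C^\an$ be the inverse image of $B'$.

For large $N$, independently of $C$, the set $\Theta$ lies over the interior of $B$. If $\Theta$ is not empty, then $s$ is not constant on $C$; otherwise $\Theta$ would be compact and open in an affine curve. On the boundary of $\Theta$ we have $|s|=|\varpi|^{-1}$. So Lemma \ref{curve} applies to $\phi=s/(s-1)$. Summing over the components, we get $\chi(z_N(W_0))=\chi(z_N(W_1))$ for all large $N$.
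\end{proof}

Thus $\chi_{I,v}$ factors through the Suslin homology $H_0(\Gm^d)$ over $L_v$. By a theorem of Suslin and Voevodsky (\cite{MVW} Theorem 5.1), the rule
\[ \{u_1,\dots,u_d\}\longmapsto([u_1]-[1])\times\dots\times([u_d]-[1]) \]
defines a homomorphism $K^M_d(L_v)\to H_0(\Gm^d)$. Composing, we obtain maps $K^M_d(L_v)/n\to\Lam$. Permuting $I$ has the same effect on them as permuting the entries of the symbol, so it multiplies them by the sign. Together they define a homomorphism
\[ c:\Gamma_c(T,C^d(\cK^\an))\lra\Lam . \]

\begin{lem}\label{stokes}
The map $c$ vanishes on the elements \eqref{cobd}. Hence it factors through $H^d_c(T,\cK^\an)$.
\end{lem}
\begin{proof}
Let $\sigma$ be as in \eqref{cell}, with $I=(a_1,\dots,a_{d-1})$. Take a compact neighborhood $B_0$ of $\sigma$ in the given open subset of $V^\sharp$. For $\delta>0$ put
\begin{align*}
B&:=\{v\in B_0\mid|\lam_a|\le\delta\ \ (a\in I),\quad\ep_a\lam_a\le\delta\ \ (a\in J)\},\\
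B_a&:=\{v\in B\mid\ep_a\lam_a\ge-\delta\}\qquad(a\in J).
\end{align*}
Fix $\delta$ so small that $B$ lies in the interior of $B_0$, the $B_a$ are pairwise disjoint, and $B_a\cap\Sigma_{(I,a)}\subset\sigma$. This is possible because no $d+1$ walls meet and $\Sigma_{(I,a)}$ is finite. Then $B_a$ is a neighborhood of $\sigma\cap\Sigma_{(I,a)}$. Put $u:=u_d$ and
\[ \phi_a:=\frac{u-e_a^{\ep_a}}{1-e_a^{\ep_a}},\qquad\phi:=u\prod_{a\in J}\frac{\phi_a}{u}. \]
By \eqref{est}, as $N\to\infty$, the function $\phi_a$ tends to $1$ uniformly on $B\cap\{\ep_a\lam_a=\delta\}$, and $\phi_a/u$ tends to $1$ uniformly on $B-B_a$.

Choose $u'_b\in\{u_b,1\}$ for $1\le b\le d-1$. Represent the product of the divisors $\{e_{a_b}=u'_b\}$ on $V$ by a one-cycle supported on their intersection. Let $C$ be the normalization of a component, and let $\Theta\subset C^\an$ be the inverse image of $B$. For large $N$, the inequalities $|\lam_a|\le\delta$ for $a\in I$ are strict on $\Theta$. So at a boundary point of $\Theta$ we have $\ep_a\lam_a=\delta$ for one $a\in J$, and the point lies outside $B_{a'}$ for $a'\ne a$. Hence $|\phi-1|\le|\varpi|$ on the boundary of $\Theta$, for large $N$ independent of $C$.

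The divisor of $\phi$ is $\sum_a(\{e_a=u^{\ep_a}\}-\{e_a=1\})$. For large $N$, the two divisors with index $a$ meet $\Theta$ only over $B_a$, and in finitely many points. Apply Lemma \ref{curve}, sum over the components, and pass to the limit. We find
\[ \sum_{a\in J}\ \sum_{v\in\sigma\cap\Sigma_{(I,a)}}\chi_{(I,a),v}\big([u'_1]\times\dots\times[u'_{d-1}]\times([u^{\ep_a}]-[1])\big)=0 . \]
The alternating sum of these equalities over the choices of the $u'_b$ is the assertion.
\end{proof}

\subsection{The class of a closed point}\label{point}
Let $x\in T$ be one of the closed points which occur in $z$. Choose $t_1,\dots,t_d\in R$ forming a regular system of parameters at $x$. Choose a Zariski neighborhood of $x$ on which $t=(t_1,\dots,t_d)$ is \'etale and has no other zero. In its analytification, choose a compact neighborhood $B\subset T$ of $x$. We include among our pairs $d$ pairs $(t_b,\rho_b)$, with radii so small that $B\cap\{|t_b|\le2\rho_b\text{ for all }b\}$ lies in the interior of $B$. To ease the notation we number these pairs by $I=(1,\dots,d)$.

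Put $\Pi:=B\cap\{|t_b|\le\rho_b\text{ for all }b\}$ and $\Pi_q:=\Pi\cap\{|t_b|=\rho_b\text{ for }b\le q\}$. The symbol $\{t_1,\dots,t_q\}$ on the subvariety $\{t_{q+1}=\dots=t_d=0\}$ is a section of $\cG^{d-q}$ near $x$. Its restrictions to $\Pi_q$ and to $\Pi_{q-1}$ are elements
\[ \xi_q\in\Gamma_c(T,C^q(\cG^{d-q,\an})),\qquad\xi'_q\in\Gamma_c(T,C^{q-1}(\cG^{d-q,\an})). \]
The differential of $C^\bullet$ sends $\xi'_q$ to $\pm\xi_q$, because the walls with index $b>q$ miss the subvariety. The differential of $\cG$ sends $\xi'_q$ to $\pm\xi_{q-1}$, because $t_1,\dots,t_{q-1}$ do not vanish on $\Pi_{q-1}$. Since $\xi_0=x$, we conclude that $[x]$ is represented by
\[ \pm\xi_d=\pm\sum_{v\in\Pi_d}\{t_1,\dots,t_d\}_{I,v}\,. \]

For $\theta\in\{0,1\}^d$, let $z_\theta$ be the zero-cycle in $B$ defined by the equations $t_b^{N-\theta_b}=\pi^{\beta_b}$ $(1\le b\le d)$. By definition,
\[ c(\xi_d)=\lim_N\ \sum_\theta(-1)^{d-\sum\theta_b}\chi(z_\theta). \]
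On the curve defined by the last $d-1$ equations, apply Lemma \ref{curve} to the compact set $B\cap\{|t_1|\le2\rho_1\}$ and the function $1-\pi^{\beta_1}/t_1^{N-\theta_1}$. For large $N$ this lets us replace the first equation by $t_1^{N-\theta_1}=0$ without changing the value of $\chi$. Treating the other equations in turn, we get $\chi(z_\theta)=\prod_b(N-\theta_b)\cdot\chi(x)$. Therefore
\[ c(\xi_d)=\lim_N\ \big((N-1)-N\big)^d\chi(x)=(-1)^d\chi(x). \]
This proves \eqref{goal}. With Lemma \ref{comp}, it completes the proof of Proposition \ref{loc} and Theorem \ref{res}. \qed

\section{Vanishing theorem for the closed fiber}\label{van}

\subsection{Setting and results}
By (S1) and (S3), we have $i^*\cH^q=0$ for $q\ge d+2$, and the stalk of
\[ \cB:=i^*\cH^{d+1} \]
at a point with residue field $F$ is $H^1_\et(F,W_r\Omega^d_{\log})$. This is zero unless the point is generic, since otherwise $\Omega^d_F=0$.

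\begin{thm}\label{vanish}
$H^{d-1}(Y,\cB)=H^{d-2}(Y,\cB)=0$.
\end{thm}

\begin{cor}\label{nis}
There are natural isomorphisms
\[ H^{2d}_\et(\cX,\Lam(d))\ \overset{\sim}{\longleftarrow}\ H^{2d}(Y,i^*\tau_{\le d}R\epsilon_*\Lam(d))\ \overset{\sim}{\lra}\ H^d(Y,i^*\cH^d). \]
\end{cor}
\begin{proof}
By the proper base change theorem, the group on the left is $H^{2d}(Y,i^*R\epsilon_*\Lam(d))$. So the left arrow is bijective by Theorem \ref{vanish}. The right arrow is bijective by \eqref{cd}.
\end{proof}

\subsection{Proof of Theorem \ref{vanish}}
The sheaf $\cB$ is the unique subsheaf of $\bigoplus_\eta\eta_*\eta^*\cB$ which has the full stalk at generic points and zero stalk elsewhere. So it is the direct image of the analogous sheaf on the normalization of $Y$. By the Bloch-Gabber-Kato theorem (\cite{BK} \S2), the sequence
\[ 0\to H^1_\et(F,\Omega^d_{\log})\to H^1_\et(F,W_r\Omega^d_{\log})\to H^1_\et(F,W_{r-1}\Omega^d_{\log})\to0 \]
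is exact. We may therefore assume that $r=1$, and replace $Y$ by a normal integral projective variety $W$ of dimension $d$ over a finite field. We resolve $\cB$ by differential forms with zeros, in the spirit of \cite{JSZ}.

Let $\omega$ be the reflexive sheaf of $d$-forms on $W$, and let $C:\omega\to\omega$ be the Cartier operator. Let $D$ be an ample effective Cartier divisor whose complement $U$ is smooth. Put
\[ \omega_D:=\omega(-D),\qquad\omega'_D:=\omega_D\cap C^{-1}(\omega_D). \]
The sheaf $\omega'_D$ is coherent over $\cO_W^p$ and contains $\omega_{pD}$. We call $D$ {\it large} if $C(I\omega_D)\supset\omega_D$, where $I$ is the ideal of $D_{\rm red}$. Since $C$ is surjective on $U$, there is an $s$ with $C(\omega)\supset\omega_{sD}$. Then $C(\omega_{pmD})\supset\omega_{(m+s)D}$ for all $m$. So all high multiples of $D$ are large.

\begin{lem}
If $D$ is large, the cokernel of $1-C:\omega'_D\to\omega_D$ is $\cB$.
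\end{lem}
\begin{proof}
At a point $w$ of $U$, the stalk of the cokernel is $H^1_\et(\cO^h_w,\Omega^d_{\log})$, which is the stalk of $\cB$ by (S3). Let $w\in D$, and let $e_1,\dots,e_l$ generate the stalk of $\omega_D$. We can write $e_a=C(e'_a)$ with $e'_a=\sum_bg_{ab}e_b$ and $g_{ab}\in\fm_w$. For $x_a\in\cO^h_w$, the form $\sum x_a^pe'_a$ lies in $\omega'_D$, and
\[ (1-C)\Big(\sum_ax_a^pe'_a\Big)=\sum_b\Big(\sum_ag_{ab}x_a^p-x_b\Big)e_b . \]
By Hensel's lemma, the coefficients on the right take all values. So the stalk of the cokernel at $w$ is zero.
\end{proof}

For large $D$, let $Q_D$ be the complex $1-C:\omega'_D\to\omega_D$ in degrees $0$ and $1$, and let $\nu_D$ be its kernel. We have exact sequences
\begin{equation}\label{les}
H^{q+1}(W,\nu_D)\to H^{q+1}(W,Q_D)\to H^q(W,\cB)\xrightarrow{\ \delta_D\ }H^{q+2}(W,\nu_D)\to H^{q+2}(W,Q_D),
\end{equation}
compatible with enlarging $D$. The groups $H^q(W,Q_D)$ are finite.

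By Grothendieck-Serre duality, $\varprojlim_mH^q(W,\omega_{mD})$ is dual to $H^{d-q}(U,\cO_U)$, and $C$ is the transpose of Frobenius. The sheaves $\omega'_{mD}$ give the same limit. Since $U$ is affine, we get
\begin{equation}\label{lim}
\varprojlim_mH^{d-1}(W,Q_{mD})=0,\qquad\varprojlim_mH^d(W,Q_{mD})=\Hom(H^1_\et(U,\Z/p),\Z/p).
\end{equation}
The map $\dlog$ sends $\cK^M_d(\cO(-2D))$ into $\nu_D$, and it is surjective at the generic point (\cite{BK} \S2). By Theorem \ref{KS}\,(1), $H^d(W,\nu_D)$ is thus generated by the classes $[x]$ of the closed points of $U$. Under the duality, $[x]$ is the functional $g\mapsto\pm{\rm Tr}_{\kappa(x)/\bF_p}\,g(x)$ on $\cO(U)$. In \eqref{lim} it is therefore, up to sign, the Frobenius element of $x$.

First take $q=d-1$. Then $\delta_D=0$ by \eqref{cd}. So the second limit in \eqref{lim} maps continuously onto the finite group $H^{d-1}(W,\cB)$. This map kills the Frobenius elements, which are dense by the \v Cebotarev density theorem. Hence $H^{d-1}(W,\cB)=0$.

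Next let $\alpha\in H^{d-2}(W,\cB)$. We claim that $\delta_D(\alpha)=0$ for every large $D$. Let $\psi:H^d(W,\nu_D)\to\Z/p$ be a homomorphism. By Theorem \ref{KS}\,(2) and Artin-Schreier theory, there is a rational function $g$ such that $\psi([x])={\rm Tr}_{\kappa(x)/\bF_p}\,g(x)$ for all closed points $x$ of a dense open subset. Choose a large $D'\ge D$ whose complement lies in this subset and which satisfies $g\,\omega_{D'}\subset\omega$. Up to sign, the pull-back of $\psi$ to $H^d(W,\nu_{D'})$ agrees with the composite map
\[ H^d(W,\nu_{D'})\lra H^d(W,\omega'_{D'})\xrightarrow{\ g\ }H^d(W,\omega)\xrightarrow{\ \rm trace\ }\Z/p, \]
since they agree on generators. By \eqref{les}, the first arrow kills $\delta_{D'}(\alpha)$. So $\psi(\delta_D(\alpha))=0$, and the claim follows.

Thus $\alpha$ lifts to each of the finite groups $H^{d-1}(W,Q_{mD})$, hence to their inverse limit. By \eqref{lim}, $\alpha=0$. This completes the proof of Theorem \ref{vanish}. \qed

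\section{Proof of Theorems \ref{main} and \ref{sst}}\label{pfmain}

\subsection{Generators and relations}
Both theorems follow from the next proposition, whose proof does not use (S4).

\begin{prop}\label{key}
\begin{enumerate}
\item[(1)] If $Z_a$ are regular curves and $\sum m_a\langle Z_a\rangle=0$ in $H^{2d}_\et(\cX,\Lam(d))$, then $\sum m_a[Z_a]=0$ in $\CH_1(\cX)/n$.
\item[(2)] $H^{2d}_\et(\cX,\Lam(d))$ is finite, and is generated by the classes $\langle Z\rangle$ of regular curves.
\item[(3)] $\CH_1(\cX)/n$ is generated by regular curves.
\end{enumerate}
\end{prop}

Indeed, the proposition shows that any homomorphism $\CH_1(\cX)/n\to H^{2d}_\et(\cX,\Lam(d))$ which sends each regular curve $Z$ to $\pm\langle Z\rangle$ is bijective. The map $\cl$ is one, by Lemma \ref{cl}. Suppose that $\cX$ is semistable. Then $H^{2d}_{Z,\et}(\cX,{\mathfrak T}_r(d))$ injects into the corresponding group for $X$, by purity at the closed point of $Z$ (\cite{Sa} Theorem 4.4.7). On $X$, both Sato's class of $Z$ and $\langle Z\rangle$ are the usual cycle class, up to sign. So $\varrho$ is also such a homomorphism.

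We prove (1) at once. By Corollary \ref{nis}, the given relation holds in $H^d(Y,i^*\cH^d)$. By \eqref{HG} and \S\ref{cyc}, the cycle $\sum m_aZ_a$ has class zero in $H^d(Y,i^*\cG)$. Now apply Theorem \ref{res}.

\subsection{Proof of Proposition \ref{key}\,(2)}
We use a standard fact on Dennis-Stein symbols.

\begin{lem}\label{DS}
Let $A$ be a local domain. Let $c,g_2,\dots,g_d$ be non-zero elements such that $1-cg_2\cdots g_d$ is a unit. Then, in $K^M_d$ of the fraction field, $\{1-cg_2\cdots g_d,g_2,\dots,g_d\}$ is a symbol of units of $A$, up to sign.
\end{lem}
\begin{proof}
Let $g\in\fm_A$. If $b$ is a unit, then $\{1-bg,g\}=-\{1-bg,b\}$. If $b\in\fm_A$, put $u:=(1-g)/(1-bg)$. Then $1-u=g(1-bu)$, and the Steinberg relation gives $\{1-bg,g\}=-\{1-bu,u\}$. These rules remove the non-units among the $g_a$ one at a time.
\end{proof}

Let $\cF$ be the image of $i^*\cH^d$ in $\bigoplus_\eta\eta_*(K^M_d(K_\eta)/n)$. By Corollary \ref{nis} and \eqref{cd}, we have $H^{2d}_\et(\cX,\Lam(d))\simeq H^d(Y,\cF)$. A regular curve with equations $f=(f_1,\dots,f_d)$ has class $\pm[\{f_1,\dots,f_d\}]_f$.

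For $m\ge1$, let $U^m\subset K^M_d(K_\eta)/n$ be generated by the symbols with an entry in $1+\fm_\eta^m$. Let $\cF=\cF^0\supset\cF^1\supset\cdots$ be the induced filtration. It is finite, because $1+\fm_\eta^m$ consists of $n$-th powers for large $m$. The functor $H^d(Y,-)$ is right exact. So it suffices to show that each $H^d(Y,{\rm gr}^m\cF)$ is finite, and is generated by images of elements of $H^d(Y,\cF^m)$ which become combinations of classes of regular curves in $H^d(Y,\cF)$.

For a generic point $\eta$, let $W$ be its closure in $Y$, and let $w\in k(X)$ be a prime element at $\eta$. Below, $y$ runs over the closed points of a small dense open subset of $W$, on which $Y$ is smooth and is defined by $w$. We write $t=(t_1,\dots,t_d)$ for elements of $\cO_{\cX,y}$ which form a regular system of parameters together with $w$. Any such $t$ defines a regular curve.

\medskip\noindent{\bf Case (i):} $m=0$. The stalk of ${\rm gr}^0\cF$ at $\eta$ is $K^M_d(\kappa(\eta))/n$. Let $I\subset\cO_W$ be the ideal of the intersection of $W$ with the union of the other components of $Y$. Lifting units, we get a map $\cK^M_d(I)/n\to{\rm gr}^0\cF$. The sum of these maps over $\eta$ is surjective at the generic points, hence on $H^d$. The assertion follows from Theorem \ref{KS}, since $[y]$ lifts to the class of the regular curve defined by $t$.

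\medskip\noindent{\bf Case (ii):} $m\ge1$. By \cite{BK} \S4, there is a surjection $\Omega^{d-1}_{\kappa(\eta)}\oplus\Omega^{d-2}_{\kappa(\eta)}\to U^m/U^{m+1}$ given by
\begin{align*}
a\,\dlog\,b_2\wedge\dots\wedge\dlog\,b_d&\longmapsto\{1+w^ma,b_2,\dots,b_d\},\\
a\,\dlog\,b_3\wedge\dots\wedge\dlog\,b_d&\longmapsto\{1+w^ma,w,b_3,\dots,b_d\},
\end{align*}
where we use the same letters for lifts. For $m=1$ we omit the second summand, as we may because $\{1+wa,w\}=-\{1+wa,-a\}$.

We claim that there are coherent subsheaves $\cE_s\subset\eta_*\Omega^{d-s}_{\kappa(\eta)}$ on $W$ $(s=1,2)$, of full rank, which are mapped into ${\rm gr}^m\cF$. Fix lifts to $k(X)$ of a $p$-basis of $\kappa(\eta)$, and take the $b$'s among them. Cover $W$ by finitely many affine open subsets of $\cX$. On each of them, write $w$ and these lifts as quotients of regular functions, all non-zero at $\eta$ except the numerator of $w$. The symbols above expand into symbols $\{1+w^ma,g_2,\dots,g_d\}$, where the $g$'s are regular and their product has order at most one at $\eta$. There is a regular function $g_0$, non-zero at $\eta$, such that $w^mg_0$ is divisible by all these products and vanishes to order $>m$ along the other components of $Y$. If $a$ is a multiple of $g_0$ in a henselian local ring, Lemma \ref{DS} shows that our symbols lie in $\cF^m$. They lie in $U^{m+1}$ along the other components. This proves the claim.

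The sum of the maps $\cE_s\to{\rm gr}^m\cF$, over $s$ and $\eta$, is surjective at the generic points, hence on $H^d$. The group $H^d(W,\cE_s)$ is finite. By Serre duality, it is generated by the classes $[\gamma/(t_1\cdots t_d)]_t$ with $\gamma\in\Omega^{d-s}_{W,y}$. Indeed, a homomorphism from $\cE_s$ to the dualizing sheaf which is orthogonal to these classes vanishes at every $y$, and so is zero.

For $s=1$ we may take $\gamma=a\,dt_2\wedge\dots\wedge dt_d$. The image of $\gamma/(t_1\cdots t_d)$ lifts to the section
\[ \{1+w^ma/t_1,t_2,\dots,t_d\}=\{t_1+w^ma,t_2,\dots,t_d\}-\{t_1,t_2,\dots,t_d\} \]
of $\cF^m$. Its class is the difference of the classes of two regular curves.

For $s=2$ and $m\ge2$ we may take $\gamma=a\,dt_3\wedge\dots\wedge dt_d$. We have (cf.\ \cite{BK} Lemma 4.1)
\[ \Big\{1+\frac{w^{m-1}a}{t_1},1+\frac w{t_2},t_3,\dots,t_d\Big\}\equiv\Big\{1+\frac{w^ma}{t_1t_2},-\frac w{t_2},t_3,\dots,t_d\Big\}\mod U^{m+1}. \]
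The class of the left side is an alternating sum of the classes of four regular curves. The right side is the image of $\gamma/(t_1\cdots t_d)$, up to the image of a section of $\cE_1$, and $\cE_1$ has been treated. This proves (2).

\subsection{Proof of Proposition \ref{key}\,(3)}
We first remove vertical curves. Let $\Gamma$ be one. The local ring of $\cX$ at its generic point is regular, so it has a regular one-dimensional quotient in which $\pi\ne0$. This gives a horizontal surface which contains $\Gamma$ and is regular at its generic point. Take a function on the surface with order one along $\Gamma$ and order zero along the other vertical prime divisors of the normalization. Its divisor shows that $\Gamma$ is rationally equivalent to a horizontal cycle.

Now let $Z$ be a horizontal integral curve. Its normalization is the spectrum of the integer ring of a $p$-adic field, which is generated over $\fo$ by one element. So the normalization embeds as a regular curve $\tilde Z$ in $\bP^1_\cX$. By (S3), we have $i^*R^q\epsilon_*\Lam(d+1)=0$ for $q\ge d+2$. Hence $H^{2d+2}_\et(\cX,\Lam(d+1))=0$, by proper base change and \eqref{cd}. The projective bundle formula then gives
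\[ H^{2d+2}_\et(\bP^1_\cX,\Lam(d+1))=c_1(\cO(1))\cdot H^{2d}_\et(\cX,\Lam(d)). \]
By (2), we can therefore write $\langle\tilde Z\rangle=\sum m_a\langle Z_a\times\{0\}\rangle$ with regular curves $Z_a\subset\cX$. By (1) for $\bP^1_\cX$, the same relation holds in $\CH_1(\bP^1_\cX)/n$. Pushing it forward, we get $[Z]=\sum m_a[Z_a]$ in $\CH_1(\cX)/n$. This completes the proof of Proposition \ref{key} and of Theorems \ref{main} and \ref{sst}. \qed

\section{Proof of Theorem \ref{dual}}\label{pfdual}

In this section all cohomology is \'etale.

\subsection{Characters of cycles}
The map $\Pic(\cX)\to\Pic(X)$ is surjective and $\Br(\cX)\to\Br(X)$ is injective. So $H^2_Y(\cX,\Gm)=0$, and Kummer theory identifies $H^3_Y(\cX,{\mathfrak T}_r(1))$ with the $p^r$-torsion subgroup of $H^3_Y(\cX,\Gm)$. By Sato's duality (\cite{Sa} Theorem 10.1.1), this group is dual to $H^{2d}(\cX,{\mathfrak T}_r(d))$. By Theorem \ref{sst}, it is therefore dual to $\CH_1(\cX)/p^r$. The projection formula shows that the pairing with a curve is computed on its normalization (cf.\ \cite{SS2} \S6.3). For $m$ prime to $p$, the same argument applies with Poincar\'e duality and the theorem of \cite{SS1}. Since $H^3_Y(\cX,\Gm)$ is torsion, we obtain the first assertion of (1).

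For $A=\cO^h_{\cX,y}$ with $y$ closed, we have $H^2(A,\Gm)=H^3(A,\Gm)=0$. So $H^3_Y(A,\Gm)=\Br(A[p^{-1}])$, which gives the second assertion of (1).

The localization sequence reads
\[ 0\lra\Br(X)/\Br(\cX)\lra H^3_Y(\cX,\Gm)\lra H^3(\cX,\Gm)\lra H^3(X,\Gm). \]
A character of $\CH_1(\cX)$ factors through $\CH_0(X)$ if and only if it kills every vertical curve $\Gamma$. The value on $\Gamma$ of an element of $H^3_Y(\cX,\Gm)$ is its image under
\[ H^3_Y(\cX,\Gm)\lra H^3(\cX,\Gm)\lra H^3(\tilde\Gamma,\Gm)\simeq\qz . \]
So the characters of finite order of $\CH_0(X)$ form the inverse image of $N(\cX)$. This is the exact sequence in (2). The groups $\CH_0(X)/m$ are finite, so the last assertion of (2) follows by Pontryagin duality. \qed

\subsection{Proof of Corollary \ref{ci}}
The case where $m$ is prime to $p$ is in \cite{SS1}. For smooth $\cX$ there is an exact sequence
\[ 0\lra H^1(Y,\qz)\lra H^3_Y(\cX,\Gm)\lra H^0(Y,i^*R^2j_*\Gm). \]
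The $p$-torsion subsheaf of $i^*R^2j_*\Gm$ is $i^*R^2j_*\mu_p$. After adjoining the $p$-th roots of unity to $k$, this sheaf has a finite filtration whose graded pieces embed in $\Omega^1_Y$ or $\Omega^2_Y$ (\cite{BK} Corollary 1.4.1). That extension has degree prime to $p$, so the sheaf has no non-zero global section. By Theorem \ref{dual}\,(1), the order of $\CH_1(\cX)/p^r$ is then that of $H^1(Y,\Z/p^r)$. By unramified class field theory, this is the order of $\CH_0(Y)/p^r$. Hence the surjections
\[ \CH_1(\cX)/p^r\lra\CH_0(X)/p^r\lra\CH_0(Y)/p^r \]
are bijective. A smooth complete intersection $Y$ of dimension $\ge3$ has no non-zero global forms of degree $1$ or $2$. It is geometrically simply connected, so the degree map $\CH_0(Y)\to\Z$ is bijective. The last assertion follows. \qed

\begin{thebibliography}{AMMN}
\bibitem[AHI]{AHI} Annala, T., Hoyois, M., Iwasa, R.: Atiyah duality for motivic spectra. arXiv:2403.01561
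\bibitem[AS]{AS} Annala, T., Shin, T.: Motivic Steenrod problem away from the characteristic. arXiv:2407.07194
\bibitem[AMMN]{AMMN} Antieau, B., Mathew, A., Morrow, M., Nikolaus, T.: On the Beilinson fiber square. Duke Math.\ J. {\bf 171}, 3707--3806 (2022)
\bibitem[BEM]{BEM} Bachmann, T., Elmanto, E., Morrow, M.: $\bA^1$-invariant motivic cohomology of schemes. arXiv:2508.09915
\bibitem[Be]{Be} Berkovich, V. G.: \'Etale cohomology for non-Archimedean analytic spaces. Inst.\ Hautes \'Etudes Sci.\ Publ.\ Math.\ {\bf 78}, 5--161 (1993)
\bibitem[BL]{BL} Bhatt, B., Lurie, J.: Absolute prismatic cohomology. arXiv:2201.06120
\bibitem[BM]{BM} Bhatt, B., Mathew, A.: Syntomic complexes and $p$-adic \'etale Tate twists. Forum Math.\ Pi {\bf 11}, e1 (2023)
\bibitem[BK]{BK} Bloch, S., Kato, K.: $p$-adic \'etale cohomology. Inst.\ Hautes \'Etudes Sci.\ Publ.\ Math.\ {\bf 63}, 107--152 (1986)
\bibitem[\v Ce]{Ce} \v Cesnavi\v cius, K.: Purity for the Brauer group. Duke Math.\ J. {\bf 168}, 1461--1486 (2019)
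\bibitem[CT]{CT} Colliot-Th\'el\`ene, J.-L.: L'arithm\'etique du groupe de Chow des z\'ero-cycles. J. Th\'eor.\ Nombres Bordeaux {\bf 7}, 51--73 (1995)
\bibitem[CTS]{CTS} Colliot-Th\'el\`ene, J.-L., Saito, S.: Z\'ero-cycles sur les vari\'et\'es $p$-adiques et groupe de Brauer. Internat.\ Math.\ Res.\ Notices 1996, 151--160
\bibitem[dJ]{dJ} de Jong, A. J.: Crystalline Dieudonn\'e module theory via formal and rigid geometry. Inst.\ Hautes \'Etudes Sci.\ Publ.\ Math.\ {\bf 82}, 5--96 (1995)
\bibitem[EW]{EW} Esnault, H., Wittenberg, O.: On the cycle class map for zero-cycles over local fields (with an appendix by Bloch, S.). Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ (4) {\bf 49}, 483--520 (2016)
\bibitem[F]{Fu} Fulton, W.: {\it Intersection Theory}. 2nd ed., Berlin, Springer, 1998
\bibitem[GL]{GL} Gazaki, E., Leal, I.: Zero-cycles on a product of elliptic curves over a $p$-adic field. arXiv:1802.03823
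\bibitem[JSZ]{JSZ} Jannsen, U., Saito, S., Zhao, Y.: Duality for relative logarithmic de Rham-Witt sheaves and wildly ramified class field theory over finite fields. Compos.\ Math.\ {\bf 154}, 1306--1331 (2018)
\bibitem[KS]{KS} Kato, K., Saito, S.: Global class field theory of arithmetic schemes. Contemp.\ Math.\ {\bf 55}, Part I, 255--331 (1986)
\bibitem[K1]{K1} Kerz, M.: The Gersten conjecture for Milnor $K$-theory. Invent.\ Math.\ {\bf 175}, 1--33 (2009)
\bibitem[K2]{K2} Kerz, M.: Ideles in higher dimension. Math.\ Res.\ Lett.\ {\bf 18}, 699--713 (2011)
\bibitem[KEW]{KEW} Kerz, M., Esnault, H., Wittenberg, O.: A restriction isomorphism for cycles of relative dimension zero. Camb.\ J. Math.\ {\bf 4}, 163--196 (2016)
\bibitem[Li]{Li} Lichtenbaum, S.: Duality theorems for curves over $p$-adic fields. Invent.\ Math.\ {\bf 7}, 120--136 (1969)
\bibitem[L\"u]{Lu} L\"uders, M.: Algebraization for zero-cycles and the $p$-adic cycle class map. Math.\ Res.\ Lett.\ {\bf 26} (2019), arXiv:1709.05622
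\bibitem[MVW]{MVW} Mazza, C., Voevodsky, V., Weibel, C.: {\it Lecture Notes on Motivic Cohomology}. Providence, Amer.\ Math.\ Soc., 2006
\bibitem[PS]{PS} Parimala, R., Suresh, V.: Zero-cycles on quadric fibrations: finiteness theorems and the cycle map. Invent.\ Math.\ {\bf 122}, 83--117 (1995)
\bibitem[RS]{RS} Raskind, W., Spiess, M.: Milnor $K$-groups and zero-cycles on products of curves over $p$-adic fields. Compositio Math.\ {\bf 121}, 1--33 (2000)
\bibitem[R]{Ro} Rost, M.: Chow groups with coefficients. Doc.\ Math.\ {\bf 1}, 319--393 (1996)
\bibitem[SS1]{SS1} Saito, S., Sato, K.: A finiteness theorem for zero-cycles over $p$-adic fields. Ann.\ of Math.\ {\bf 172}, 1593--1639 (2010)
\bibitem[SS2]{SS2} Saito, S., Sato, K.: Zero-cycles on varieties over $p$-adic fields and Brauer groups. Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ (4) {\bf 47}, 505--537 (2014)
\bibitem[Sa]{Sa} Sato, K.: $p$-adic \'etale Tate twists and arithmetic duality (with an appendix by Hagihara, K.). Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ (4) {\bf 40}, 519--588 (2007)
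\bibitem[Su]{Su} Suwa, N.: A note on Gersten's conjecture for logarithmic Hodge-Witt sheaves. $K$-Theory {\bf 9}, 245--271 (1995)
\bibitem[T]{Ta} Tang, L.: The ${\mathbf P}^1$-motivic Gysin map. arXiv:2604.24888
\bibitem[V1]{V1} Voevodsky, V.: Cancellation theorem. Doc.\ Math.\ Extra Volume: Andrei A. Suslin's Sixtieth Birthday, 671--685 (2010)
\bibitem[V2]{V2} Voevodsky, V.: On motivic cohomology with $\Z/l$-coefficients. Ann.\ of Math.\ {\bf 174}, 401--438 (2011)
\end{thebibliography}
\end{document}
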